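# Simulated annealing samples mean-field spin glasses up to the shattering threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every mixed $p$-spin model of bounded degree without external field, spherical or Ising, we prove that simulated annealing samples the Gibbs measure in polynomial time, with vanishing total variation error, at every inverse temperature below the predicted dynamical threshold $\beta_d$. Earlier samplers stop at or before the stochastic localization threshold. Conversely, at all but countably many temperatures between the dynamical and static transitions, we prove that the Gibbs measure shatters and annealing falls out of equilibrium.

## 1. Introduction

### 1.1 The problem

Let $\xi(t)=\sum_{p=2}^{p_*}c_pt^p\not\equiv0$ with $c_p\ge0$. Sums over $p$ range over those with $c_p>0$. The state space is the sphere $\{x\in\mathbb R^n:|x|^2=n\}$ or the cube $\{\pm1\}^n$, with uniform measure $\mu_0$. Put
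$$\theta_p=\sqrt{c_p}\,n^{-(p-1)/2},\qquad s(x)=\bigoplus_p\theta_px^{\otimes p},\qquad H(x)=\langle G,s(x)\rangle,$$
where $G$ has independent standard Gaussian entries. With $R(x,y)=\langle x,y\rangle/n$, we have $\langle s(x),s(y)\rangle=n\xi(R(x,y))$. Define
$$\mu_\beta(dx)\propto e^{\beta H(x)}\mu_0(dx),\qquad L_\beta(G)=\int e^{\beta H-\beta^2n\xi(1)/2}\,d\mu_0 .$$

Let $\psi(\gamma)=\gamma/(1+\gamma)$ on the sphere, and $\psi(\gamma)=\mathbb E\tanh^2(\gamma+\sqrt\gamma Z)$ with $Z\sim N(0,1)$ on the cube. The dynamical (or shattering) threshold and the static threshold are
$$\beta_d=\sup\{\beta:\psi(\beta^2\xi'(q))<q\text{ for all }q\in(0,1]\},$$
$$\beta_c=\sup\{\beta:n^{-1}\log L_\beta\to0\text{ in probability}\}.$$
Physicists predict that local dynamics reach equilibrium efficiently exactly up to $\beta_d$ [KT, CHS]. It has been open whether any polynomial-time algorithm samples up to $\beta_d$.

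### 1.2 Previous results

**Sphere.** Huang, Montanari and Pham [HMP] sample in total variation when
$$\beta^2\xi''(q)<(1-q)^{-2}\quad\text{for all }q\in[0,1).$$
This defines a threshold $\beta_{SL}$, which they show is a barrier for stochastic localization algorithms. Huang, Mohanty, Rajaraman and Wu [HMRW] prove that annealing succeeds in the same range. For $\xi=t^3$, one has $\beta_{SL}^2=9/8$ and $\beta_d^2=4/3$. For $\xi=t^p$ with $p\to\infty$, these squares tend to $e^2/4$ and $e$. The gap is still recorded as open in October 2026 [DHMR].

**Cube.** For general $\xi$, Glauber dynamics mixes rapidly at sufficiently small $\beta$ [ABXY, AJKPV]. El Alaoui, Montanari and Sellke [EMS2] sample in normalized Wasserstein distance on part of the stochastic localization range. For the Sherrington–Kirkpatrick model, where $\beta_d=\beta_c$, the whole high-temperature phase was settled in 2026 [LSS, OAI, HLY, DHMR].

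**Shattering.** Decompositions into separated clusters are known for pure models with large $p$ [EMS3, GJK, E]. Ben Arous and Jagannath [BJ] prove a free-energy form of shattering for pure spherical models on part of the predicted range.

### 1.3 New results

Let $P_t^\beta$ be the semigroup of Langevin dynamics on the sphere, with generator $\Delta+\beta\nabla H\cdot\nabla$. On the cube, let it be the semigroup of heat-bath Glauber dynamics with rate one per site. *Simulated annealing* starts from $\mu_0$ and, for $j=1,\dots,n^3$, runs the dynamics at inverse temperature $j\beta/n^3$ for time $n^2$.

**Theorem 1.** *On the sphere or the cube, let $0<\beta<\beta_d$. There is $c>0$ such that for large $n$, with probability at least $1-n^{-c}$ over $G$, the output law $\nu$ of simulated annealing satisfies*
$$\|\nu-\mu_\beta\|_{TV}\le n^{-c}.$$
*On the same event, the bound holds with any longer stages.*

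Call $\beta$ *regular* if some $q\in(0,1)$ satisfies
$$q=\psi(\beta^2\xi'(q)),\qquad \beta^2\xi''(q)\,\psi'(\beta^2\xi'(q))<1.\tag{1}$$
All but countably many $\beta>\beta_d$ are regular. Indeed, $b(q)=\psi^{-1}(q)/\xi'(q)$ is analytic on $(0,1)$, has infimum $\beta_d^2$, and diverges at $1$. The largest solution of $b(q)=\beta^2$ satisfies (1) unless $\beta^2$ is a critical value of $b$. For pure spherical models with $p\ge3$, every $\beta>\beta_d$ is regular.

**Theorem 2.** *On the sphere or the cube, let $\beta<\beta_c$ be regular. There are $c,\eta,\varepsilon_0>0$ such that, for each fixed $\beta'\in(\beta,\beta+\varepsilon_0)$, the following hold with probability tending to one.*

*(a) There are sets $\mathcal C_1,\mathcal C_2,\dots$ at mutual distance at least $\eta\sqrt n$ with $\mu_\beta(\mathcal C_j)\le e^{-cn}$ and $\mu_\beta(\bigcup_j\mathcal C_j)\ge1-e^{-cn}$.*

*(b) Start the dynamics from $\mu_\beta$ and run it for time at most $e^{cn}$, with any nondecreasing, piecewise constant schedule in $[\beta,\beta']$. The final law is at total variation distance $1-o(1)$ from $\mu_{\beta'}$.*

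The gain in Theorem 1 is the temperature range. Below $\beta_{SL}$, [HMRW] obtain a smaller error. We do not treat fixed-temperature dynamics from a uniform start. Theorem 2 does not assert that cluster diameters are smaller than their separation.

*Remark (discrete time).* On the cube, annealing makes $O(n^6)$ updates. On the sphere, consider $dY=(\beta\nabla\tilde H(Y)-Y)\,dt+\sqrt2\,dB$, where $\tilde H(y)=H(\sqrt n\,y/|y|)$ and $Y_0\sim N(0,I)$. Its angular part is Langevin dynamics run at the independent random speed $n/|Y|^2$. With high probability, $|Y|/\sqrt n$ stays in $[1/2,2]$ for polynomial time, and there the drift is Lipschitz. The standard Girsanov bound for the Euler scheme then gives a polynomial-time algorithm.

### 1.4 Method

Theorem 2 uses an idea of Celentano, Fan and Mei [CFM], developed for $\mathbb Z_2$-synchronization. A stable fixed point of the state evolution of approximate message passing (AMP) creates a local well of the TAP free energy, correlated with the planted signal. The Sudakov–Fernique inequality builds the walls, and AMP supplies a point near the bottom. This local structure governs algorithms at finite $n$, with no control of the global landscape.

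We let a Gibbs sample play the role of the signal. Above $\beta_d$, their construction attaches a well to each typical sample, and the wells label the clusters. This gives Theorem 2.

Below $\beta_d$ we need a new argument. There is no positive fixed point, so AMP started at the sample decays to zero. We show that, to leading order, each AMP step changes the energy by a divergence. Summing over steps solves the Poisson equation for the energy up to $o(1)$. Annealing needs only this one observable to relax, so no Poincaré inequality is required.

We also borrow planting [AC], the $H_{-1}$ norm [KV], tree expansions of AMP [BLM, MW], and Talagrand's convexity argument for lower tails [T].

Constants $C,c>0$ do not depend on $n$. We use the standard bounds
$$\sup_{|x|^2\le n}|H(x)|\le Cn,\qquad\sup_{|x|^2\le n}|\nabla H(x)|\le C\sqrt n,\tag{2}$$
which hold with probability $1-e^{-cn}$.

## 2. Reduction to a decomposition of the energy

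In Sections 2–5, rescale $\xi$ so that the target inverse temperature is $1<\beta_d$. Now $\beta$ ranges over $(0,1]$, and all constants are uniform in $\beta$.

Under the *planted law* $\mathbb P_\beta$, we take $x\sim\mu_0$ and $G=\beta s(x)+W$, with $W$ an independent standard Gaussian. Then $G$ has density $L_\beta$ with respect to its original law $\mathbb P_0$, and the law of $x$ given $G$ is $\mu_\beta$. Write $\|\cdot\|_{L^2}$ for the norm under $\mathbb P_\beta$, and set
$$X=\langle W,s(x)\rangle=H(x)-\beta n\xi(1).$$

For $f=f(G,x)$, the averaged Dirichlet form is $\mathcal E(f)=\mathbb E_\beta|\nabla_xf|^2$ on the sphere. On the cube it is $\mathcal E(f)=\sum_i\mathbb E_\beta(f-E_if)^2$, where $E_i$ is conditional expectation given $(G,x_{-i})$. Let $\|B\|_{-1}$ be the least constant such that
$$|\mathbb E_\beta[fB]|\le\|B\|_{-1}\,\mathcal E(f)^{1/2}$$
for all $f\in L^2$ that are smooth in $x$. If $\|B\|_{-1}<\infty$, then $\mathbb E_\beta[B\mid G]=0$.

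**Proposition 3.** *We have $\|\mathbb E_\beta[X\mid G]\|_{L^2}\le C$. Moreover,*
$$X=B+g(G)+r,\qquad\|B\|_{-1}\le C\sqrt n,\qquad\|r\|_{L^2}\le Cn^{-c}.$$

We prove this in Sections 3–5. First we deduce Theorem 1.

**Lemma 4.** *For $t\ge0$, $\mathbb P_0(\log L_\beta\le-t)\le Ce^{-ct^2}$.*

*Proof.* The function $F=\log L_\beta$ is convex in $G$, and $\nabla F=\beta\mu_\beta(s)$. Gaussian integration by parts gives
$$\mathbb E_\beta[FX]=\mathbb E_\beta\langle\nabla F,s(x)\rangle=\beta^{-1}\mathbb E_\beta|\nabla F|^2.$$
By Proposition 3 and $\mathbb E_\beta X=0$, the left side is at most $C(\operatorname{Var}_\beta F)^{1/2}$. By symmetry, the law of $F$ given $x$ does not depend on $x$. So the Gaussian Poincaré inequality gives $\operatorname{Var}_\beta F\le\mathbb E_\beta|\nabla F|^2$. Together these yield
$$\operatorname{Var}_\beta F\le\mathbb E_\beta|\nabla F|^2\le C\beta^2.$$
Also $\frac d{d\beta}\mathbb E_\beta F=\mathbb E_\beta X+\mathbb E_\beta\langle\nabla F,s(x)\rangle\in[0,C]$, so $|\mathbb E_\beta F|\le C$.

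For large $C$, the set $\mathcal G=\{|F|\le C,\ |\nabla F|\le C\}$ therefore has $\mathbb P_\beta(\mathcal G)\ge1/2$. Hence $\mathbb P_0(\mathcal G)\ge e^{-C}/2$. Convexity gives $F(G)\ge-C-C\operatorname{dist}(G,\mathcal G)$, and Gaussian concentration finishes the proof. ∎

*Proof of Theorem 1.* Let $T=n^2$, $\bar H_\beta=H-\mu_\beta(H)$, $h_\beta=P_T^\beta\bar H_\beta$ and $f=P_T^\beta h_\beta$. Then $\mu_\beta(f)=0$. The spectral theorem gives $\|f\|_{L^2}\le\|h_\beta\|_{L^2}$ and $\mathcal E(f)\le\|h_\beta\|_{L^2}^2/T$. By reversibility and Proposition 3,
$$\|h_\beta\|_{L^2}^2=\mathbb E_\beta[fX]=\mathbb E_\beta[f(B+r)]\le C\big(\sqrt{n/T}+n^{-c}\big)\|h_\beta\|_{L^2}.$$
Consequently
$$\mathbb E_0\big[L_\beta\,\mu_\beta(|h_\beta|)\big]\le Cn^{-c}.\tag{3}$$

Let $\beta_j=j/n^3$. On the event (2), uniformly in $x$ and $j$,
$$\frac{d\mu_{\beta_{j-1}}}{d\mu_{\beta_j}}=1-n^{-3}\bar H_{\beta_j}+O(n^{-4}).$$
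Markov kernels contract total variation, so
$$\|\nu-\mu_1\|_{TV}\le\sum_j\|\mu_{\beta_{j-1}}P_T^{\beta_j}-\mu_{\beta_j}\|_{TV}\le n^{-3}\sum_j\mu_{\beta_j}(|h_{\beta_j}|)+\frac Cn.$$
The same bound holds for longer stages. By Lemma 4, $\min_jL_{\beta_j}\ge e^{-C\sqrt{\log n}}$ with probability at least $1-1/n$. Average (3) over $j$ and apply Markov's inequality. ∎

## 3. AMP on formal trees

Nothing in this section depends on $n$ or $\beta$.

### 3.1 Diagrams

A *diagram* $\Gamma$ of degree $k$ has $k$ *nodes*. Each node has an arity $p$ and $p$ numbered *slots*. The set of all slots is partitioned into *sites*. A site is *odd* if it has an odd number of slots, and is a *leaf* if it has one. In the spherical case, sites may have at most two slots.

View $\Gamma$ as a bipartite multigraph on nodes and sites, with slots as edges. Its Euler characteristic is
$$\chi=\#\text{nodes}+\#\text{sites}-\#\text{slots}.$$
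A *pointed* diagram has a distinguished site. Isomorphisms permute nodes and preserve arities, slot numbers, sites and anything distinguished.

For a formal sum $a=\sum a_\Gamma\Gamma$ over isomorphism classes, define
$$\|a\|_z^2=\sum_\Gamma a_\Gamma^2\,|\operatorname{Aut}\Gamma|\,z^{k(\Gamma)}c(\Gamma),\qquad c(\Gamma)=\prod_{\text{nodes}}c_p.$$
Call $a$ *tame* if $\|a\|_z<\infty$ for some $z>1$. Equivalently, its degree-$k$ part satisfies $\|a_k\|_1\le Ce^{-ck}$.

A class of degree $k$ has $k!/|\operatorname{Aut}\Gamma|$ versions with nodes numbered $1,\dots,k$. So if $a_k$ is written as $\sum b_\Gamma\Gamma$ over numbered diagrams, then
$$\|a_k\|_1^2\le k!\sum b_\Gamma^2\,c(\Gamma),\tag{4}$$
with equality when $b$ is invariant under renumbering. This has two consequences.

**Operations that keep the nodes.** Suppose such an operation sends each numbered diagram of degree $k$ to a sum of at most $d$ diagrams, and produces each output at most $d$ times. By (4) and the Schur test, its norm in degree $k$ is at most $d$. Thus forgetting a distinguished site or slot preserves tameness. So does the operator $M$ that sums over all ways of merging a leaf into another site. Its norm in degree $k$ is at most $(p_*k)^2$.

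**Adding a node.** On pointed diagrams, let $A$ add a node with one slot in the distinguished site and all other slots leaves, summing over the arity and the choice of slot. Numbering the new node $k+1$ in (4) shows that $A$ has norm at most $\sqrt{(k+1)\xi'(1)}$ in degree $k$. For tame $v$, therefore,
$$\Big\|\frac{A^\ell v_k}{\ell!}\Big\|_1\le\Big[\binom{k+\ell}{\ell}\frac{\xi'(1)^\ell}{\ell!}\Big]^{1/2}\|v_k\|_1\le Ce^{-c(k+\ell)}.\tag{5}$$
Here we used $\binom{k+\ell}\ell\le(1+\varepsilon)^k(1+1/\varepsilon)^\ell$ with $\varepsilon$ small. Hence $e^{\pm A}$ preserves tameness. Adding a disjoint node does too, by the same numbering argument.

A *flow* is a formal sum of pointed diagrams whose distinguished site is odd. Put
$$\omega(t)=1-t\ \text{ on the sphere},\qquad\omega(t)=e^{-t}\ \text{ on the cube}.$$
The *boundary* $\partial v$ of a flow is $\omega(A)v$ with the distinguished site forgotten. Each coefficient of $\partial v$ depends on finitely many coefficients of $v$. Section 4 shows that $\partial$ is the leading term of integration by parts under $\mu_\beta$.

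### 3.2 Every leaf is a boundary

The next lemma is the only place where $\beta_d>1$ is used.

**Lemma 5.** *Let $a$ be a tame sum of diagrams of Euler characteristic $\chi$, each having a leaf. Then $a=\partial v$ for a tame flow $v$ of Euler characteristic $\chi$. If the diagrams of $a$ are connected, so are those of $v$.*

*Proof.* Fix $z\in(1,\beta_d^2)$ and write $\|\cdot\|=\|\cdot\|_z$. Since $\psi'(0)=1$, we have $\beta_d^2\xi''(0)\le1$. Thus
$$\psi(z\xi'(q))<q\ \text{ on }(0,1],\qquad z\xi''(0)<1.\tag{6}$$

*Step 1: rooted trees.* Consider tree diagrams with a root site. The root has one extra, virtual slot, which counts towards its size and parity. To *graft* a rooted tree at a leaf, identify its root with that leaf, whose slot replaces the virtual one. Let $\mathbf1$ be the tree with no nodes, so that grafting $\mathbf1$ changes nothing. Multiply trees by identifying their roots.

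For a sum $m$ of rooted trees, define $\mathcal N(m)$ as follows. Place one slot of a $p$-node at the root, graft $m$ at each of its other slots, and sum over $p$ and the choice of root slot. Since slots are numbered,
$$\|\mathcal N(m)\|^2=z\xi'(\|m\|^2).$$
Counting permutations of identical branches gives $\|\mathcal N(m)^j\|^2=j!\,\|\mathcal N(m)\|^{2j}$. Different powers are orthogonal. So for a power series $\phi=\sum\phi_jt^j$,
$$\|\phi(\mathcal N(m))\|^2=|\phi|_\gamma^2:=\sum_j\phi_j^2\,j!\,\gamma^j,\qquad\gamma=z\xi'(\|m\|^2).\tag{7}$$
The map $m\mapsto\phi(\mathcal N(m))$ is a formal AMP step, and (7) is its state evolution.

*Step 2: admissible steps.* Call $\phi=1-\omega\pi$ *admissible* if $\pi$ is a constant (sphere) or an even polynomial (cube). Then $|\phi|_\gamma$ and $|\phi'|_\gamma$ are finite for all $\gamma$. We claim that for $\gamma>0$,
$$\inf_{\phi\text{ admissible}}|\phi|_\gamma^2\le\psi(\gamma).\tag{8}$$
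On the sphere, this is $\min_\pi\{(1-\pi)^2+\pi^2\gamma\}=\gamma/(1+\gamma)$.

On the cube, let $Y\sim N(\gamma,\gamma)$, and let $\mathrm{He}_j$ be the monic Hermite polynomials for variance $\gamma$. The map $t^j\mapsto\mathrm{He}_j(Y-\gamma)$ is an isometry from $|\cdot|_\gamma$ into $L^2$. By the generating function, it sends $e^{-t}t^j$ to $e^{\gamma/2-Y}\mathrm{He}_j(Y)$. The admissible series therefore map onto the functions $1-e^{-Y}\tilde\pi(Y)$ with $\tilde\pi$ an even polynomial.

Now $\tanh Y=1-e^{-Y}\operatorname{sech}Y$. Weighting the law of $Y$ by $e^{-2Y}$ gives $N(-\gamma,\gamma)$. Polynomials are dense in $L^2$ of the symmetrization of this measure, so even polynomials approximate $\operatorname{sech}$. This proves (8).

*Step 3: costs.* Let $\operatorname{cost}(m)$ be the infimum of $\|v\|$ over flows $v$ on rooted trees with $\partial v=m$. It is subadditive. Put $w=\mathcal N(\mathbf1)$. For admissible $\phi$,
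$$\operatorname{cost}(\mathbf1-\phi(w))<\infty.\tag{9}$$
Indeed, $\pi(w)$ pointed at the root is a flow, because the virtual slot makes the root odd. Its boundary is $\omega(w)\pi(w)$.

Next, if $\|m\|^2,\|m'\|^2\le q$, then
$$\operatorname{cost}\big(\phi(\mathcal N(m))-\phi(\mathcal N(m'))\big)\le|\phi'|_{z\xi'(q)}\sqrt{z\xi''(q)}\ \operatorname{cost}(m-m').\tag{10}$$
To see this, let $\partial v=m-m'$ and $m_u=m'+u(m-m')$. Since $\partial$ acts only at the distinguished site, the difference on the left is the boundary of
$$\int_0^1\phi'(\mathcal N(m_u))\;D\mathcal N(m_u)[v]\,du.$$
The derivative $D\mathcal N(m_u)[v]$ has $p(p-1)$ orthogonal terms of arity $p$, so its squared norm is $z\xi''(\|m_u\|^2)\|v\|^2$. Every automorphism fixes the branch containing the distinguished site, so the norm of the product is the product of the norms. This proves (10).

*Step 4: iteration.* By (6), choose $\bar q\in(0,1)$ and $\rho<1$ with $e^{z\xi'(\bar q)}z\xi''(\bar q)\le\rho^2$. Start at $m^0=\mathbf1$ and put $m^{t+1}=\phi_t(\mathcal N(m^t))$ with $\phi_t$ admissible. By (9), (10) and induction, $\operatorname{cost}(\mathbf1-m^t)<\infty$ for every $t$.

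By (6)–(8) and compactness, while $\|m^t\|^2\in[\bar q,1]$ we can choose $\phi_t$ to decrease it by a fixed amount. So $\|m^{t_0}\|^2\le\bar q$ for some finite $t_0$.

From then on use $\phi=1-\omega$, which satisfies $|\phi|_\gamma^2\le\gamma e^\gamma$ and $|\phi'|_\gamma^2\le e^\gamma$. By (7) and (10), for $t\ge t_0$,
$$\|m^{t+1}\|\le\rho\|m^t\|,\qquad\operatorname{cost}(m^{t+1}-m^{t+2})\le\rho\operatorname{cost}(m^t-m^{t+1}).$$
Summing $\mathbf1=\sum_t(m^t-m^{t+1})$ gives a flow $v^*$ with $\partial v^*=\mathbf1$ and $\|v^*\|_z<\infty$.

*Step 5: grafting.* Choose one leaf in each diagram of $a$ and graft $v^*$ there. The resulting flow $v$ has $\partial v=a$. Grafting trees preserves $\chi$ and connectedness.

If we remember the slot of the chosen leaf, distinct pairs (diagram, tree) give non-isomorphic results. The number of automorphisms of a result is at most the product of the two numbers. So this decorated sum is tame, and forgetting the slot preserves tameness. ∎

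## 4. From diagrams to polynomials

Let $\varrho$ be the standard Gaussian density on the space of $W$. The Wick ordering of a polynomial $F$ is defined by
$$:\!F(W)\!:\ \varrho(W)=F(-\nabla)\varrho(W).\tag{11}$$
Homogeneous Wick polynomials of different degrees are orthogonal. Also $\mathbb E[(:\!\langle T,W^{\otimes k}\rangle\!:)^2]\le k!\,|T|^2$, with equality for symmetric $T$.

For a diagram of degree $k\ge1$, set
$$Q_\Gamma=\beta^{k-1}\sum_{\iota:\text{sites}\to[n]}\ \prod_{\text{odd sites }\sigma}x_{\iota(\sigma)}\ :\!\prod_{\text{nodes }\alpha}\theta_{p(\alpha)}W_{\iota(\alpha)}\!:\ .$$
Here $\iota(\alpha)$ is the tuple of labels on the slots of $\alpha$. The sum is over all $\iota$ on the sphere, and over **injective** $\iota$ on the cube.

If $\Gamma$ is pointed at an odd site, define $Q^i_\Gamma$ by fixing that site's label to be $i$ and omitting its factor $x_i$. Extend $Q$ and $Q^i$ linearly to formal sums, discarding degrees above
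$$K=\lceil\log^2n\rceil.$$
Note that $e^{-cK}$ is smaller than every power of $n$.

**Lemma 6.** *For large $n$, every sum $a$ and flow $v$ of Euler characteristic $\chi$ satisfy*
$$\|Q(a)\|_{L^2}^2\le2n^\chi\|a\|_1^2,\qquad\sum_i\|Q^i(v)\|_{L^2}^2\le2n^\chi\|v\|_1^2.$$

*Proof.* By a rotation or sign changes, assume $x=(1,\dots,1)$. By orthogonality, fix the degree $k\le K$. Use the invariant numbered representation in (4).

Fix the arities of the numbered nodes. All diagrams then have the same number $b$ of sites, and $\prod\theta_p^2=c(\Gamma)n^{\chi-b}$. Let $T_\Gamma$ be the indicator tensor of the slot labelings allowed by $\Gamma$. It suffices to show that the Gram matrix of the $T_\Gamma$ has norm at most $2n^b$.

On the cube, these tensors have disjoint supports of size at most $n^b$.

On the sphere, $\langle T_\Gamma,T_{\Gamma'}\rangle=n^{b-j}$, where $b-j$ is the number of blocks in the join of the two partitions. A block of the join that is not a common site contains at least two sites of one partition. There are at most $2j$ such blocks, and they contain at most $3j$ sites of $\Gamma'$. Given $\Gamma$, these sites determine $\Gamma'$. If $N$ is the number of slots, there are therefore at most $N^{6j}$ choices of $\Gamma'$. Each row sum is at most $n^b\sum_j(N^6/n)^j\le2n^b$.

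For flows, add one slot carrying the index $i$ to the distinguished site, and repeat the argument. ∎

Below, $O(\cdot)$ refers to the $L^2$ norm.

**Lemma 7.** *Let $v$ be a tame flow of Euler characteristic $\chi$. Then*
$$Q(\partial v)=B+Q(a')+n^{-1}Q(a'')+O(n^{\chi/2-1}),\qquad\|B\|_{-1}\le Cn^{\chi/2}.\tag{12}$$
*The sums $a'$ and $a''$ are tame, independent of $n$ and $\beta$, and of Euler characteristics $\chi-1$ and $\chi+1$. Every diagram of $a''$ has a leaf. If the diagrams of $v$ are connected, so are those of $a'$.*

*Proof on the sphere.* Let $u$ be the part of $v$ of degree less than $K$. The joint density of $(x,G)$ is $\varrho=\varrho(G-\beta s(x))$. At fixed $G$, define the vector field $U_i(x)=Q^i(u)\varrho$, using the same formula for all $x\in\mathbb R^n$. With $\Pi=I-xx^{\mathsf T}/n$, put
$$B=-\varrho^{-1}\operatorname{div}_{\rm sphere}(\Pi U).$$
Integration by parts gives $\mathbb E_\beta[fB]=\mathbb E_\beta\sum_i(\nabla f)_iQ^i(u)$. So $\|B\|_{-1}\le Cn^{\chi/2}$ by Lemma 6.

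To compute $B$, use
$$\operatorname{div}_{\rm sphere}(\Pi U)=\sum_{i,j}\Pi_{ij}\,\frac{\partial U_i}{\partial x_j}-\Big(1-\frac1n\Big)\langle x,U\rangle.$$
Write $U_i$ in the form (11). The derivative in $x_j$ acts in one of two ways:

- It replaces $x$ by $e_j$ at an undistinguished leaf.
- It acts on $\varrho$ as $\beta\langle\partial s/\partial x_j,-\nabla_G\rangle$. This adds a node with $e_j$ in one slot and $x$ in the others.

Contracting with $\Pi_{ij}=\delta_{ij}-x_ix_j/n$ gives the exact identity
$$-B=Q(Au)-Q(u)+Q(M_0u)-n^{-1}Q(Du)-n^{-1}Q((\lambda-2)u).$$
Here $M_0$ sums over merges of the distinguished leaf with another leaf. The operator $D$ adds a disjoint $p$-node whose slots are all leaves, with weight $p$, summed over $p$. Finally, $\lambda$ multiplies a diagram by its number of leaves.

All three operators preserve tameness. Take $a'=M_0v$ and $a''=-Dv$. By Lemma 6, the last term is $O(n^{\chi/2-1})$, and replacing $u$ by $v$ costs $O(n^Ce^{-cK})$. ∎

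*Proof on the cube.* Let $s_i(x)$ be the part of $s(x)$ supported on tuples containing the index $i$. Then $|s_i(x)|^2\le\xi'(1)$. Write $x_iQ^i(v)=\;:\!F_i(W)\!:$ and define
$$V_i=\;:\!F_i(W)\,e^{-\beta\langle W,s_i(x)\rangle}\!:\,,\qquad B=\sum_iV_i,$$
where the exponential is expanded as a power series.

Wick multiplication by $\langle W,s_i\rangle^\ell/\ell!$ has norm at most $[\binom{k+\ell}\ell\xi'(1)^\ell/\ell!]^{1/2}$ in degree $k$. By (5) and Lemma 6, the series converges and $\sum_i\|V_i\|_{L^2}^2\le Cn^\chi$. The terms of $B$ of degree above $K$ contribute $O(n^Ce^{-cK})$.

In (11), the exponential acts as translation by $\beta s_i(x)$. Therefore
$$V_i\,\varrho(G-\beta s(x))=\big(F_i(-\nabla)\varrho\big)\big(G-\beta(s(x)-s_i(x))\big).$$
The argument on the right does not depend on $x_i$. The coefficients of $F_i$ are odd in $x_i$, because labelings are injective. Hence $E_iV_i=0$, and
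$$\mathbb E_\beta[fB]=\sum_i\mathbb E_\beta[(f-E_if)V_i].$$
Cauchy–Schwarz gives $\|B\|_{-1}\le Cn^{\chi/2}$.

Now expand the part of $B$ of degree at most $K$, grouping terms by which labels coincide. Consider a numbered diagram $\Gamma$ and the $\ell$th term of the exponential. They produce every extension of $\Gamma$ by $\ell$ numbered nodes that each meet the distinguished site. Each extension occurs once, with coefficient $(-1)^\ell/\ell!$.

The extensions of Euler characteristic $\chi$ are exactly the terms of $A^\ell\Gamma$. An extension of characteristic $\chi-j$ arises from one of these by $j$ merges of a leaf into another site. To see this, keep one slot of each new node in the distinguished site, detach its other slots, and merge them back one at a time. Thus
$$B=Q(\partial v)+\sum_{j\ge1}Q(a^{(j)})+O(n^Ce^{-cK}),$$
where $a^{(j)}$ has characteristic $\chi-j$ and $|a^{(j)}|\le M^je^A|v|$ coefficientwise, with the distinguished site forgotten.

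In particular, $a^{(1)}$ is tame. By Lemma 6, the terms with $j\ge2$ have total norm at most
$$Cn^{\chi/2}\sum_{k\le K}e^{-ck}\sum_{j\ge2}\Big(\frac{(p_*k)^2}{\sqrt n}\Big)^j\le Cn^{\chi/2-1}.$$
Take $a'=-a^{(1)}$ and $a''=0$. ∎

## 5. Proof of Proposition 3

Lemmas 5–7 show that if $a$ is tame of characteristic $\chi$ and all its diagrams have leaves, then
$$Q(a)=B+O(n^{(\chi-1)/2}),\qquad\|B\|_{-1}\le Cn^{\chi/2}.\tag{13}$$

**First round.** Let $a$ be the sum over $p$ of the single $p$-node whose slots are all leaves. It has $\chi=1$. On the sphere, $X=Q(a)$. On the cube, $X$ is the sum of $Q_\Gamma$ over all one-node diagrams. Those with $\chi\le-1$ contribute $O(n^{-1/2})$, and we absorb those with $\chi=0$ into $a'$ below. In both cases, Lemma 5 and (12) give
$$X=B_1+Q(a')+n^{-1}Q(a'')+O(n^{-1/2}),\qquad\|B_1\|_{-1}\le C\sqrt n.$$
Here $a'$ is a tame sum of connected diagrams with $\chi=0$, and $a''$ is a tame sum of diagrams with leaves and $\chi=2$. By Lemma 6, $X=B_1+O(1)$. This proves $\|\mathbb E_\beta[X\mid G]\|_{L^2}\le C$.

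**Second round.** Apply (13) to $a''$ and to the part of $a'$ whose diagrams have leaves. We obtain
$$X=B+Q(a^\circ)+O(n^{-1/2}),\qquad\|B\|_{-1}\le C\sqrt n,$$
where $a^\circ$ is the leafless part of $a'$. A connected graph with $\chi=0$ and minimum degree at least two is a cycle. So $a^\circ$ is a tame sum of cycles of $2$-nodes. There are at most $2^k$ such cycles of degree $k$, with coefficients at most $C^k$ in absolute value.

**Cycles.** For such a cycle $\Gamma$, let $\tilde Q_\Gamma$ be the polynomial $Q_\Gamma$ evaluated at $G$ instead of $W$. There are no odd sites, so $\tilde Q_\Gamma$ depends only on $G$.

Substitute $G=W+\beta s(x)$. The binomial formula for Hermite polynomials gives one term for each set $S$ of nodes at which $\beta s(x)$ is chosen. The empty set gives $Q_\Gamma$, and the full set gives a constant.

Any other $S$ consists of $d\ge1$ arcs. Each node of $S$ contributes a factor $O(1/n)$, and each of the $|S|-d$ interior sites contributes at most $n$. The term is thus $Q_{\Gamma\setminus S}$ times a coefficient at most $C^kn^{-d}$. The diagram $\Gamma\setminus S$ consists of $d$ paths, so it has $\chi=d$ and at most $(2k)^d$ automorphisms. By Lemma 6, the term has norm at most $C^k(2k/n)^{d/2}$. Summing over $S$,
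$$Q_\Gamma=\tilde Q_\Gamma-\text{const}+O(C^kn^{-1/2}).$$

Use this for $k\le\delta\log n$, with $\delta$ small enough that the total error is $O(n^{-1/4})$. By tameness and Lemma 6, the longer cycles contribute $O(n^{-c\delta})$. Hence $Q(a^\circ)=g(G)+O(n^{-c})$. This proves Proposition 3 and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Rescale so that $\beta=1<\beta_c$. Let $q$ satisfy (1), and put $\gamma=\xi'(q)$ and $Y\sim N(\gamma,\gamma)$. Let $f(y)=y/(1+\gamma)$ on the sphere and $f(y)=\tanh y$ on the cube. Then $\mathsf m=f(Y)$ satisfies
$$\mathbb E\mathsf m=\mathbb E\mathsf m^2=q,\qquad\mathbb Ef'(Y)=1-q,\qquad\mathbb Ef'(Y)^2=\mathbb E[(1-\mathsf m)^2f'(Y)]=\psi'(\gamma).\tag{14}$$
On the sphere these are immediate. On the cube they follow from Gaussian integration by parts and the symmetry $\mathbb E[\mathsf m\,g(\mathsf m^2)]=\mathbb E[\mathsf m^2g(\mathsf m^2)]$.

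Let $h(t)=\int_0^tf^{-1}$, with domain $I=\mathbb R$ or $I=[-1,1]$ respectively. On $\Omega=\{m\in I^n:|m|^2=qn\}$, define
$$F(m)=\frac1n\Big(H(m)-\sum_ih(m_i)\Big).$$
Up to sign and an additive constant, this is the TAP free energy on $\Omega$.

### 6.1 A TAP well near a planted sample

The following lemma adapts the well construction of [CFM, Section 4.2].

**Lemma 8.** *There are $\delta\in(0,q/2)$, $\eta>0$ and a level $F_0$ such that, with $\mathbb P_1$-probability at least $1-e^{-cn}$,*
$$\sup_{m\in\Omega:\ \delta\le|R(x,m)-q|\le\delta+\eta}F(m)<F_0<\sup_{m\in\Omega:\ |R(x,m)-q|<\delta}F(m).\tag{15}$$

*Proof.* Assume $x=(1,\dots,1)$. Write $W(m)=\langle W,s(m)\rangle$, so that $H(m)=n\xi(R(x,m))+W(m)$. Define
$$\Lambda(\varepsilon)=\mathbb E\sup_{t\in I}\big[Yt-h(t)+\varepsilon(t-t^2/2)\big],\qquad F_*=\xi(q)-\gamma q+\Lambda(0).$$
Since $h''\ge1$, the function $\Lambda$ is $C^2$ near zero. At $\varepsilon=0$ the maximizer is $\mathsf m$. Implicit differentiation and (14) give $\Lambda'(0)=q/2$ and $\Lambda''(0)=\psi'(\gamma)$.

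*The walls.* For $m,m'\in\Omega$ with overlap $r$,
$$\mathbb E(W(m)-W(m'))^2=2n(\xi(q)-\xi(r))\le2n\gamma(q-r)=\gamma|m-m'|^2.$$
By Sudakov–Fernique, expected suprema can only increase if $W(m)$ is replaced by $\sqrt\gamma\langle g,m\rangle$ with $g\sim N(0,I_n)$. On $\Omega$ we have $n^{-1}\sum_i(m_i-m_i^2/2)=R(x,m)-q/2$. Hence, for small $d$ and $\varepsilon$,
$$\mathbb E\sup_{|R(x,m)-q-d|\le\eta}F\le\xi(q+d)-\gamma(q+d)-\varepsilon(q/2+d)+\Lambda(\varepsilon)+C\eta.$$
With $\varepsilon=d/\psi'(\gamma)$, the right side is
$$F_*-\tfrac12\big(1/\psi'(\gamma)-\xi''(q)\big)d^2+o(d^2)+C\eta.$$
The coefficient in parentheses is positive by (1). Take $d=\pm\delta$ with $\delta$ small, and then $\eta$ small. Both expected suprema are then at most $F_*-2\kappa$ for some $\kappa>0$. Set $F_0=F_*-\kappa$.

*The interior.* We use the following case of state evolution [EMS1, Proposition 3.1]. Let $f_t$ be Lipschitz functions. Let $z^0$ have i.i.d. entries distributed as $Z_0\in L^2$, independent of $W$. Define $m^{-1}=0$, $m^t=f_t(z^t)$ and
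$$z^{t+1}=\nabla W(m^t)-\xi''(\mathbb E[M_tM_{t-1}])\,\mathbb E[f_t'(Z_t)]\,m^{t-1}.$$
Here $M_{-1}=0$ and $M_t=f_t(Z_t)$. The sequence $(Z_t)_{t\ge1}$ is centered Gaussian, independent of $Z_0$, with $\mathbb E[Z_{j+1}Z_{k+1}]=\xi'(\mathbb E[M_jM_k])$. Then coordinate averages of pseudo-Lipschitz functions of $(z^0,\dots,z^t)$ converge in probability to the corresponding expectations.

Take $Z_0\sim N(0,\gamma)$ and $f_t=f(\gamma+\cdot)$, as in Bolthausen's iteration [B]. Every $M_t$ has the law of $\mathsf m$. The overlaps $r_t=\mathbb E[M_tM_{t-1}]$ satisfy $r_1=q^2$ and $r_{t+1}=\Psi(r_t)$. Here $\Psi(r)=\mathbb E[f(Y)f(Y')]$, for jointly Gaussian copies with covariance $\xi'(r)$.

By Hermite expansion, $\Psi$ is nonnegative, increasing and convex on $[0,q]$. Also $\Psi(q)=q$ and $\Psi'(q)=\xi''(q)\psi'(\gamma)<1$. So $r_t\to q$.

To evaluate the energy, replace $f_t$ by $uf_t$ in the last step, for $u\in[0,1]$. State evolution and Gaussian integration by parts give
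$$n^{-1}\langle m^t,\nabla W(um^t)\rangle\to(1-q)\big[\xi'(ur_t)+ur_t\xi''(ur_t)\big].$$
Integrating over $u$, with (2) for domination, gives $W(m^t)/n\to(1-q)\xi'(r_t)$. Therefore, as $n\to\infty$ and then $t\to\infty$,
$$F(m^t)\to\xi(q)+\gamma(1-q)-\mathbb Eh(\mathsf m)=F_*,$$
since $\mathbb E[Y\mathsf m]=\gamma$.

Both $R(x,m^t)$ and $|m^t|^2/n$ tend to $q$. We can move $m^t$ into $\Omega$ while changing $F$ and $R$ by $o(1)$. On the sphere, rescale it. On the cube, move it towards $0$ or towards $\operatorname{sign}(m^t)$. So the last supremum in (15) exceeds $F_*-\kappa/2$ with probability tending to one.

All these suprema are $Cn^{-1/2}$-Lipschitz in $W$. Gaussian concentration now gives (15) with probability $1-e^{-cn}$. ∎

**Lemma 9.** *With $\mathbb P_1$-probability at least $1-e^{-cn}$,*
$$\mu_1\{y:R(x,y)\ge q/8\}\le e^{-cn}.\tag{16}$$

*Proof.* Choose $b>1$ with $n^{-1}\log L_b\to0$ under $\mathbb P_0$. For every $\varepsilon>0$ and large $n$, we have $\mathbb P_b(|\log L_b|\le\varepsilon n)\ge e^{-\varepsilon n}/2$. Gaussian concentration under $\mathbb P_b$ then forces $\mathbb E_b\log L_b=o(n)$. Hence
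$$\mathbb P_b(L_1>e^{2\varepsilon n})\le\mathbb P_b(L_b>e^{\varepsilon n})+e^{\varepsilon n}\mathbb P_0(L_1>e^{2\varepsilon n})\le e^{-c_\varepsilon n}.$$
Also $\mathbb P_1(L_1<e^{-\varepsilon n})\le e^{-\varepsilon n}$. Finally,
$$L_1(bs(x)+W)\ge e^{(b-1)n\xi(q/8)}\,L_1(s(x)+W)\,\mu_1\{y:R(x,y)\ge q/8\}.$$
Take $\varepsilon=(b-1)\xi(q/8)/4$. ∎

### 6.2 The wells label the clusters

By Gaussian integration by parts, $\mathbb E_0\log L_b$ is nonincreasing in $b$. With concentration, this gives $L_b=e^{o(n)}$ in $\mathbb P_0$-probability for every $b<\beta_c$. For any event $\mathcal B$ depending on $(G,x)$, we have $\mathbb P_b(\mathcal B)=\mathbb E_0[L_b\,\mu_b(\mathcal B)]$. So an event of exponentially small planted probability has exponentially small Gibbs mass, with $\mathbb P_0$-probability tending to one.

*Proof of (a).* Call $x$ *good* if (15) and (16) hold. By the preceding paragraph, good points have $\mu_1$-mass at least $1-e^{-cn}$. Give each good $x$ the nonempty label
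$$\mathcal M(x)=\{m\in\Omega:F(m)\ge F_0,\ |R(x,m)-q|<\delta\}.$$
The clusters are the sets of good points with equal labels.

Suppose $x,x'$ are good and $|x-x'|\le\eta\sqrt n$. Every $m\in\mathcal M(x)$ has $|R(x',m)-q|<\delta+\eta$. By (15) for $x'$, it lies in $\mathcal M(x')$. By symmetry the labels agree. So distinct clusters are $\eta\sqrt n$-separated.

Let $\mathcal C$ be a cluster of positive mass, and let $m$ belong to its label. Then $R(x,m)\ge q/2$ on $\mathcal C$, so the barycenter of $\mu_1(\cdot\mid\mathcal C)$ has squared norm at least $qn/4$. Some $x\in\mathcal C$ therefore has mean overlap at least $q/4$ with this conditional measure. For that $x$,
$$\mu_1\big(R(x,\cdot)\ge q/8\mid\mathcal C\big)\ge q/8.$$
By (16), $\mu_1(\mathcal C)\le(8/q)e^{-cn}$. ∎

*Proof of (b).* Take $\varepsilon_0<\beta_c-1$. The height
$$\Theta(x)=\sup\{F(m):m\in\Omega,\ |R(x,m)-q|<\delta\}$$
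is constant on each cluster. At fixed $(x,W)$, passing from $\mathbb P_1$ to $\mathbb P_{\beta'}$ raises $\Theta$ by at least $3\Delta:=(\beta'-1)\xi(q/2)$. Let $\Theta_n=\mathbb E_1\Theta$. By concentration and the transfer above, with high $\mathbb P_0$-probability,
$$\mu_1(\Theta<\Theta_n+\Delta)=1-o(1),\qquad\mu_{\beta'}(\Theta>\Theta_n+2\Delta)=1-o(1).$$
It remains to show that the dynamics ends in its initial cluster.

On the event (2), $d\mu_a/d\mu_b\le e^{C|a-b|n}$. Each stage preserves upper bounds on the density with respect to its invariant measure. Since the schedule is monotone, the law at every time is at most $e^{C\varepsilon_0n}\mu_1$. For small $\varepsilon_0$, the state at any given time is therefore good with probability $1-e^{-cn}$.

There is a constant $\tau>0$ such that, from any state, the process moves by more than $\eta\sqrt n$ within time $\tau$ with probability at most $e^{-cn}$. On the cube, this is a Poisson tail bound for the number of updates. On the sphere, $R(x_0,x_t)$ has bounded drift by (2), and its martingale part has quadratic variation at most $2t/n$.

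Take a union bound over a time grid of mesh at most $\tau$, up to time $e^{c'n}$ with $c'$ small. With probability $1-o(1)$, all grid states are good and consecutive ones are within $\eta\sqrt n$. They therefore all lie in one cluster. ∎
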